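\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbf C}
\newcommand{\Om}{\Omega}
\newcommand{\pa}{\partial}
\newcommand{\ov}{\overline}
\newcommand{\ep}{\epsilon}
\newcommand{\Ha}{\mathcal H}
\newcommand{\tW}{\widetilde W}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fq}{\mathfrak q}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\aut}{aut}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{The size of the boundary of a bounded domain with a compact quotient}
\author{Claude}
\date{Autonomous unpublished manuscript}

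\begin{abstract}
We prove a dichotomy, in the spirit of Bowen's theorem on quasi-Fuchsian groups, for bounded domains in $\C^n$ on which a discrete group of automorphisms acts with compact quotient. First, if the boundary has finite $(2n-1)$-dimensional Hausdorff measure, then the domain is biholomorphic to a bounded symmetric domain. No smoothness, convexity or algebraicity is assumed. Second, if the domain is irreducible and not symmetric, then there is an $\ep>0$ such that the boundary of every bounded domain biholomorphic to it has upper box dimension at least $2n-1+\ep$. The proofs combine a scaling method, in which the base points are selected by a measure, with Tolsa's theorem on analytic capacity.
\end{abstract}

\maketitle

\section{Introduction}

\noindent Let $\Om\subset\C^n$ be a bounded domain. We say that $\Om$ has a \emph{compact quotient} if $\Om/\Gamma$ is compact for some discrete subgroup $\Gamma$ of its automorphism group $\Aut(\Om)$; torsion is allowed. Bounded symmetric domains have compact quotients \cite{Borel}. So do the universal covers of Kodaira fibrations, which are realized as bounded domains by simultaneous uniformization (see \cite{Griffiths}). The former can be taken to be convex, whereas the usual realizations of the latter are fibred by quasidiscs.

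Many theorems say that a domain with a compact quotient and a boundary of some special form is symmetric. Wong \cite{Wong} and Rosay \cite{Rosay} showed that a $C^2$ boundary forces $\Om$ to be the ball, and Zimmer \cite{Zimmer} lowered this to $C^{1,1}$. Pinchuk \cite{Pinchuk} dealt with piecewise $C^2$ homogeneous domains and Frankel \cite{Frankel1} with convex domains. Mittal and Verma \cite{MV}, whose paper is our starting point, studied Fridman's invariant relative to models with a cocompact automorphism group, and used scaling to characterize both the ball and, at a generic corner of an analytic polyhedron, the polydisc. The convex and the piecewise $C^2$ cases have recently been extended to quotients of finite volume in \cite{KLW} and \cite{PW}, and the question of Koll\'ar and Pardon \cite{KP} on semialgebraic domains is answered in \cite{OpenAI}. Each of these results starts from a local description of the boundary.

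\medskip

Our first theorem shows that no such description is needed. It is enough that the boundary is not too large.

\begin{thm}\label{A}
Let $\Om\subset\C^n$ be a bounded domain with a compact quotient. If $\pa\Om$ has finite $(2n-1)$-dimensional Hausdorff measure, then $\Om$ is biholomorphic to a bounded symmetric domain.
\end{thm}

\noindent This contains Frankel's theorem for bounded convex domains, and the theorem of \cite{OpenAI} for domains in $\C^n$ (that paper also allows open subsets of affine varieties). The group must be discrete, since the non-symmetric homogeneous domains have bounded semialgebraic realizations.

\medskip

The second theorem is quantitative. Bowen \cite{Bowen} proved that the limit set of a cocompact quasi-Fuchsian group is a circle or has dimension greater than one, and Bishop and Jones \cite{BJ} extended this to other Kleinian groups. We prove a counterpart in several variables, in which the automorphisms are not assumed to extend to the boundary. Call $\Om$ \emph{irreducible} if it is not biholomorphic to a product of two manifolds of positive dimension.

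\begin{thm}\label{B}
Let $\Om\subset\C^n$ be a bounded domain with a compact quotient. Suppose that $\Om$ is irreducible and not biholomorphic to a bounded symmetric domain or, more generally, that $\Aut(\Om)$ is discrete. Then there is an $\ep>0$ such that
\[
\int_{\Om'}\dist(x,\pa\Om')^{\ep-1}\,dV(x)=\infty
\]
for every bounded domain $\Om'\subset\C^n$ biholomorphic to $\Om$. In particular, the upper box dimension of $\pa\Om'$ is at least $2n-1+\ep$.
\end{thm}

\noindent Thus an irreducible domain with a compact quotient is symmetric exactly when the infimum of the upper box dimension of the boundary, over its bounded realizations, equals $2n-1$. We do not obtain the corresponding statement for Hausdorff dimension, and quotients of finite volume are not treated here.

\medskip

As in \cite{Frankel1} and \cite{Zimmer}, the aim is to turn Euclidean translations into a one-parameter group of automorphisms by scaling, and then to use a splitting theorem of the Nadel--Frankel type (section 3). Two difficulties are new. The boundary may have no point at which a model domain can be identified, and the scaled maps need not form a normal family. For the first, we slice $\Om$ by parallel complex lines and show in section 4 that a planar boundary of dimension close to one is nearly straight at most of the places where it carries analytic capacity. This rests on Tolsa's work, and is related to the theorem of Mattila, Melnikov and Verdera \cite{MMV} on Ahlfors regular sets. For the second, we scale a single vector field, at points which are typical for a measure with plurisubharmonic density. The limit is a foliation whose leaves are parametrized by half-planes, and this yields the one-parameter group (section 5). The two theorems are proved in section 6.

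\section{Notation and terminology}

\noindent We write $\Delta(x,r)$ for a disc in $\C$, $N_t(E)$ for the closed $t$-neighbourhood of a set $E$, $\Ha^k$ for Hausdorff measure, and $dA$, $dV$ for Lebesgue measure in the plane and in higher dimensions. The analytic capacity of a compact set $E\subset\C$ is $\capa(E)$. Its elementary properties, including Painlev\'e's inequality $\capa(E)\le\Ha^1(E)$ and Vitushkin's localization operator, are in \cite[Chapter 1]{TolsaBook}.

For a bounded open set $G\subset\C^m$ and a unit vector $v$, the \emph{slices} of $G$ are its intersections with the complex lines parallel to $v$, and
\[
\delta(x)=\sup\{r: x+\Delta(0,r)v\subset G\}
\]
is the distance from $x$ to the boundary of its slice. If $G$ is pseudoconvex, then $-\log\delta$ is plurisubharmonic.

A bounded domain with a compact quotient is complete hyperbolic and taut \cite[Lemma 3.2]{MV}, hence pseudoconvex. By \cite{CY,MY} it has a complete K\"ahler--Einstein metric $g$ with $\mathrm{Ric}=-g$. On any complex manifold $M$ such a metric is unique, so that $\Aut(M)$ is a Lie group acting properly by isometries. Its Lie algebra $\aut(M)$ consists of the holomorphic vector fields that are complete in real time.

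\section{Some remarks on domains with a compact quotient}

\noindent We need the splitting theorem of Nadel \cite{Nadel} and Frankel \cite{Frankel2} for domains that may not be simply connected and for groups with torsion, so a proof is included. The discussion of orbits in it follows ideas of Wolf \cite{Wolf}.

\begin{lem}\label{bochner}
Let $M$ have a complete K\"ahler--Einstein metric with $\mathrm{Ric}=-g$, and let $\Gamma\subset\Aut(M)$ be discrete and cocompact.
\begin{enumerate}
\item[(i)] A holomorphic section $\sigma$ of $(T^{1,0}M)^{\otimes k}$, $k\ge1$, which each $\gamma\in\Gamma$ multiplies by a constant is zero.
\item[(ii)] No non-zero abelian subalgebra of $\aut(M)$ is $\Gamma$-invariant.
\end{enumerate}
\end{lem}

\begin{proof}
(i) If $\sigma\ne0$, Bochner's formula shows that the distributional Laplacian of $\log|\sigma|^2$ is bounded below by a positive constant. The gradient of this function is $\Gamma$-invariant, so the Laplacian has integral zero over $M/\Gamma$. This is a contradiction.

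(ii) Let $X_1,\dots,X_k$ be a basis of such a subalgebra. The closure of the group that they generate is abelian and acts properly and effectively, so its principal isotropy group is trivial. Hence the $X_i$ are linearly independent over $\mathbf R$ at some point. For $X\in\aut(M)$ the function $\dv X=\pa_iX^i+X^i\pa_i\log\det g$ is purely imaginary, and the Einstein equation gives $\ov Y(\dv X)=\langle X,Y\rangle$ for every $(1,0)$ vector $Y$. If $Y\in\aut(M)$ commutes with $X$, then
\[
0=(Y+\ov Y)\dv X=\langle X,Y\rangle-\langle Y,X\rangle .
\]
So the Hermitian Gram matrix of the $X_i$ is real, and $X_1\wedge\dots\wedge X_k\not\equiv0$. This contradicts (i).
\end{proof}

\begin{prop}\label{split}
A bounded domain $\Om$ with a compact quotient is biholomorphic to $D\times W$, where $D$ is a bounded symmetric domain, $W$ is a closed complex submanifold of $\Om$ with a complete K\"ahler--Einstein metric of negative Ricci curvature, and $\Aut(W)$ is discrete and cocompact. Either factor may be a point.
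\end{prop}

\begin{proof}
Let $H$ be the identity component of $\Aut(\Om)$ and $\fh$ its Lie algebra. By lemma \ref{bochner}(ii), $\fh$ has no non-zero characteristic abelian ideal, so it is semisimple. For $z\in\Om$ let $\fq=\fq_z\subset\fh_\C$ be the subalgebra of fields vanishing at $z$, and let $\fn=\fq^\perp$ with respect to the Killing form. A covector $\xi$ at $z$ defines a linear form on $\fh_\C$, hence an element $m(\xi)\in\fh_\C$, and these elements fill out $\fn$. The functions $\mathrm{tr}\,(\mathrm{ad}\,m(\xi))^k$ are $\Gamma$-invariant holomorphic tensors as in lemma \ref{bochner}(i), so they vanish. Thus $\fn$ consists of nilpotent elements. It is therefore isotropic, that is, $\fn\subset\fq$, and it is a subalgebra because $[\fq,\fn]\subset\fn$. So $\fn$ lies in the nilradical of a Borel subalgebra, and $\fq=\fn^\perp$ is parabolic.

The isotropy algebra $\fk=\fh\cap\fq$ belongs to a compact group, so the Killing form is non-degenerate on $\fk_\C=\fq\cap\ov\fq$. The space $\fn\cap\ov\fn$ lies in $\fk_\C$ and is orthogonal to it, hence is zero. This gives $\fq+\ov\fq=\fh_\C$ and therefore
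\begin{equation}\label{open}
\fh+\fq=\fh_\C .
\end{equation}
In particular the orbits of $H$ are complex submanifolds.

Two parabolic subalgebras share a Cartan subalgebra, so $\fk$ contains a Cartan subalgebra of $\fh$. Let $\fk'\supset\fk$ be the fixed algebra of a Cartan involution and let $\alpha$ be a root of $\fk'$. Then $\fq$ contains the root space of $\alpha$ or of $-\alpha$. If it contained only one, the orbit of $z$ under the corresponding $\mathfrak{su}(2)$ would be a compact complex curve in $\Om$. Hence $\fk=\fk'$.

Consequently $\dim\fq_z$ is constant, and $z\mapsto\fq_z$ is an $H$-equivariant holomorphic map into a flag manifold. By \eqref{open} every orbit in its image is open, so the image is a single open orbit $D$. The stabilizer of $\fq_z$ in $H$ normalizes $\fk$. It is therefore the connected group $K$ with Lie algebra $\fk$, and this group fixes $z$. Thus each orbit in $\Om$ maps biholomorphically onto $D=H/K$. This is a symmetric space of non-compact type with an invariant complex structure, hence a bounded symmetric domain. If $W$ is the fibre through $z$, then $(hK,w)\mapsto hw$ is a biholomorphism $D\times W\to\Om$.

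All elements of $\aut(\Om)$ are tangent to the first factor, so $\aut(W)=0$. The group $\Gamma$ normalizes $H$ and acts cocompactly on $W=\Om/H$. Finally, the volume form of $g$ is $H$-invariant, so it is the product of the invariant volume form of $D$ and a volume form on $W$. Taking Ricci forms shows that $g$ is a product metric, which gives the metric on $W$.
\end{proof}

\noindent Let $\tW$ denote the universal cover of $W$.

\begin{lem}\label{twist}
If $S\in\aut(\tW)$ is multiplied by a positive constant under each deck transformation, then $S=0$.
\end{lem}

\begin{proof}
For a positive character $\chi$ of the deck group let $E_\chi\subset\aut(\tW)$ be its eigenspace. Only finitely many of these are non-zero, and $E_1=\aut(W)=0$. If one is non-zero, then squaring $\chi$ repeatedly we find $\chi$ with $E_\chi\neq0$ and $E_{\chi^2}=0$. This $E_\chi$ is abelian. The lifts of the elements of $\Aut(W)$ form a discrete cocompact group which permutes the eigenspaces, so a subgroup of finite index preserves $E_\chi$. This contradicts lemma \ref{bochner}(ii).
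\end{proof}

\begin{lem}\label{extend}
Let $O$ be a non-empty open subset of a connected complex manifold $M$, and let $\psi:O\to W$ be holomorphic. Suppose that for each $\gamma\in\Aut(W)$ the map $\gamma\circ\psi$ extends to a holomorphic map $\psi_\gamma:M\to\C^n$ with values in $\ov W$. Then $\psi_{\rm id}(M)\subset W$.
\end{lem}

\begin{proof}
Since $W=\ov W\cap\Om$, the set $\psi_{\rm id}^{-1}(W)$ is open. Let $O'$ be a component of it that meets $O$. On $O'$ we have $\psi_\gamma=\gamma\circ\psi_{\rm id}$. Let $x_i\in O'$ converge to $x\in M$, and choose $\gamma_i$ so that the points $\psi_{\gamma_i}(x_i)$ stay in a compact subset of $W$. The maps $\psi_\gamma$ are uniformly bounded, hence equicontinuous, so $\psi_\gamma(x)\in W$ for some $\gamma=\gamma_i$. By continuity $\psi_{\rm id}(x)=\gamma^{-1}\psi_\gamma(x)\in W$. Thus $O'$ is closed, and $O'=M$.
\end{proof}

\section{Behaviour of planar open sets near the boundary}

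\noindent Let $U\subset\C$ be bounded and open, and put $\delta(\zeta)=\dist(\zeta,\C\setminus U)$ and $K_t=\{\delta=t\}$. Let $\zeta\in U$, $d=\delta(\zeta)$ and $c,\eta\in(0,1]$. We call $\zeta$ \emph{$c$-dense} if some holomorphic $f$ on $U$ satisfies $|f|\le1$ and $|f'(\zeta)|\ge c/d$. We call $\zeta$ \emph{$\eta$-flat} if there are a real line $\ell$ and a number $t\in(0,d/2]$ such that
\begin{gather}
\ell\cap\Delta(\zeta,d/\eta)\subset N_{\eta d}(\C\setminus U),\label{flat1}\\
\Ha^1\big(K_t\cap\Delta(\zeta,d/\eta)\setminus N_{\eta d}(\ell)\big)\le\eta d.\label{flat2}
\end{gather}
Let $\mathrm{Bad}(c,\eta)$ be the set of points that are $c$-dense but not $\eta$-flat. For an open set in $\C^m$ these notions refer to its slices. The dense points and the flat points then form Suslin sets, so they are Lebesgue measurable. This section is devoted to the following estimate.

\begin{thm}\label{planar}
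There is a constant $C=C(c,\eta)$ such that for all $U$ and all $s\in(0,1)$,
\[
\int_{\mathrm{Bad}(c,\eta)}\delta^{s-1}\,dA\le Cs^{1/11}\int_U\delta^{s-1}\,dA .
\]
\end{thm}

\noindent We first relate density to capacity.

\begin{lem}\label{dense}
Let $K\subset\C$ be compact with $\Ha^1(K)<\infty$, and let $f$ be holomorphic off $K$ with $|f|\le1$. Suppose that $\dist(\zeta,K)\ge d/2$ and $|f'(\zeta)|\ge c/d$. Then $\capa(K\cap\ov\Delta(\zeta,Rd))\ge c'd$, where $R\ge1$ and $c'>0$ depend only on $c$.
\end{lem}

\begin{proof}
Put $E=K\cap\ov\Delta(\zeta,Rd)$. Vitushkin localization gives $f=f_1+f_2$, where both terms are bounded by an absolute constant, $f_1$ is holomorphic off $E$ and vanishes at infinity, and $f_2$ is holomorphic on $\Delta(\zeta,Rd/2)$. For large $R$ we have $|f_2'(\zeta)|\le c/(2d)$. The standard bound $|f_1(x)|\le\|f_1\|_\infty\capa(E)/\dist(x,E)$ and Cauchy's estimate give $|f_1'(\zeta)|\le C\capa(E)/d^2$.
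\end{proof}

\noindent For a measure $\mu$ put
\[
\beta(x,t)^2=\inf_\ell\ t^{-3}\int_{\Delta(x,t)}\dist(y,\ell)^2\,d\mu(y),
\]
the infimum being over all lines. Fix a smooth function $0\le\chi\le1$ which equals $1$ on $[0,1/2]$ and $0$ on $[1,\infty)$, and set $k_\rho(x)=\rho^{-2}x\,\chi(|x|/\rho)$. The deep result that we use is this.

\begin{thm}\label{tolsa}
There is an absolute constant $C$ such that every compact set $E\subset\C$ carries a positive measure $\mu$ with $\capa(E)\le C\mu(E)$, with $\mu(\Delta(x,t))\le t$ for all discs, and with
\begin{gather}
\int\!\!\int_0^\infty\beta(x,t)^2\,\frac{\mu(\Delta(x,t))}{t}\,\frac{dt}t\,d\mu(x)\le C\mu(E),\label{T1}\\
\sum_{\rho\in2^{\mathbf Z}}\int|k_\rho*\mu|^2\,d\mu\le C\mu(E).\label{T2}
\end{gather}
\end{thm}

\noindent Tolsa \cite{Tolsa1} provides a measure with the first two properties whose Menger curvature is at most $\mu(E)$, and Azzam and Tolsa \cite{AT} show that \eqref{T1} follows. Given linear growth and \eqref{T1}, one has $\|k*\mu\|_{L^2(\mu)}^2\le C\mu(E)$ for every smooth odd kernel with $|\nabla^jk(x)|\le|x|^{-1-j}$, $j=0,1,2$; see \cite{GS} and the earlier paper \cite{Tolsa2}. Applying this to the finite sums $\sum\pm k_\rho$ and averaging over the signs gives \eqref{T2}.

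\step{A packing estimate:}

\medskip

\noindent Fix $a\in(0,1/10)$ and a compact set $K$ for which $\sigma=\Ha^1|_K$ is finite. A \emph{lattice disc} is a closed disc $B$ with radius $r=r_B\in2^{\mathbf Z}$ and centre in $r(\mathbf Z+i\mathbf Z)$. We write $\lambda B$ for the concentric disc of radius $\lambda r$. Call $B$ \emph{bad} if $\capa(K\cap B)\ge ar$ and no line $\ell$ satisfies both
\begin{equation}\label{good}
\sigma\big(a^{-1}B\setminus N_{ar}(\ell)\big)\le ar\qquad\text{and}\qquad \ell\cap a^{-1}B\subset N_{ar}(K).
\end{equation}

\begin{prop}\label{pack}
If $\mathcal B$ is a family of bad lattice discs whose radii take at most $L$ values, then $\sum_{B\in\mathcal B}r_B\le C(a)L^{10/11}\sigma(K)$.
\end{prop}

\begin{proof}
The constants $c$ and $C$ in this proof depend only on $a$. The family $\mathcal B$ is finite, and $\sigma(B)\ge ar_B$ for each member. Let $M=L^{1/11}$. By bounded overlap at each radius, the discs with $\sigma(200a^{-1}B)>Mr_B$ contribute at most $CL\sigma(K)/M$ to the sum. Discard them. It remains to prove that $\sum r_B\le CM^{10}\sigma(K)$ for the others.

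Fix $B_0\in\mathcal B$, of radius $r_0$, and let $\mu$ be given by theorem \ref{tolsa} for $K\cap B_0$. Then $cr_0\le\mu(\C)\le r_0$, and linear growth gives $\mu=h\sigma$ with $0\le h\le1$. Let $\theta=c_1/M$. Consider the discs $B\in\mathcal B$ that meet $B_0$ and have $r_B\le r_0$. Call such a disc \emph{light} if $\mu(5B)<\theta r_B$, and \emph{heavy} otherwise. By Vitali's covering lemma the union of the light discs has $\mu$-measure at most $\theta a^{-1}\sigma(3B_0)$. This is at most $\mu(\C)/2$ if $c_1=c_1(a)$ is small. We claim that
\begin{equation}\label{heavy}
\sum_{B\ \rm heavy}r_B\le CM^{10}r_0 .
\end{equation}

Let $B$ be heavy, of radius $r$. Put $B'=10a^{-1}B$, and let $\rho$ be the power of $2$ in $(ar/16,ar/8]$. In one of the nine standard shifted dyadic grids there is a square $P$ with $B'\subset P\subset200a^{-1}B$. Let $h_P$ be the $\sigma$-average of $h$ on $P$, and let $h_\rho$ be the conditional expectation of $h$, for $\sigma$, on the squares of side $\rho$ of that grid. Define
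\[
I_1=\inf_\ell\frac1{r^3}\int_{B'}\dist(y,\ell)^2d\mu,\quad
I_2=\frac1r\int_{B'}|k_\rho*\mu|^2d\mu,\quad
I_3=\frac1r\int_{B'}|h_\rho-h_P|^2d\sigma .
\]
Use \eqref{T1} with $x\in5B$ and $20r/a\le t\le40r/a$ for $I_1$, use \eqref{T2} for $I_2$, and use the orthogonality of martingale differences for $I_3$. This gives
\[
\sum_{B\ \rm heavy}(\theta^2I_1+I_2+I_3)\,r_B\le Cr_0 .
\]
So \eqref{heavy} follows if we show that $\max_i I_i\ge\ep:=c_2\theta^8$ for a small $c_2=c_2(a)$. Suppose not, and take a line $\ell$ with $\int_{B'}\dist(y,\ell)^2d\mu\le\ep r^3$. We check that $\ell$ satisfies \eqref{good}, although $B$ is bad.

Let $S\subset B'$ be the union of the grid squares of side $\rho$ that meet $a^{-1}B\setminus N_{ar}(\ell)$. Its distance from $\ell$ is at least $ar/2$, so $\mu(S)\le C\ep r$. Since $h_P\ge\theta/M$,
\[
\frac\theta M\,\sigma(S)\le\mu(S)+\int_S|h_\rho-h_P|\,d\sigma\le C(\ep M)^{1/2}r .
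\]
Hence $\sigma(S)\le ar$, which is the first condition.

If the second condition fails, there is a point of $\ell\cap a^{-1}B$ at distance more than $ar$ from $K$. After a rigid motion this point is $0$ and $\ell=\mathbf R$. Let $\mu'$ be the restriction of $\mu$ to $B'\cap\{|\Im x|\le\rho\}$. Then $(\mu-\mu')(B')\le C\ep r$, and $\mu'$ does not charge $\{|\Re x|\le2\rho\}$. We may assume that $\mu'(5B\cap\{\Re x<0\})\ge\theta r/4$. Set
\[
\psi(x)=\big(\Re x+(a^{-1}+6)r\big)^+\ \text{ if }\Re x<0,\qquad \psi(x)=0\ \text{ otherwise}.
\]
As $k_\rho$ is odd,
\begin{equation}\label{anti}
\int\psi\,\Re(k_\rho*\mu')\,d\mu'=\frac12\iint\big(\psi(x)-\psi(y)\big)\,\Re k_\rho(x-y)\,d\mu'(x)\,d\mu'(y).
\end{equation}
On the support of $\psi\mu'$ we have $|k_\rho*(\mu-\mu')|\le C\ep$. Since $I_2<\ep$, the left side is at most $C\ep^{1/2}r^2$. On the right, any two points that contribute lie on the same side of the imaginary axis, so the integrand is non-negative. Choose a set $Q\subset5B\cap\{\Re x<0\}$ of diameter at most $\rho/2$ with $\mu'(Q)\ge c\theta r$. On $Q\times Q$ the integrand is $\rho^{-2}(\Re(x-y))^2$. Linear growth and the choice of $\ell$ give, respectively,
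\[
\iint_{Q\times Q}|x-y|^2d\mu'd\mu'\ge\frac{\mu'(Q)^4}8,\qquad \iint_{Q\times Q}(\Im(x-y))^2d\mu'd\mu'\le C\ep r^4 .
\]
So the right side of \eqref{anti} is at least $c\theta^4r^2$. For small $c_2$ this is a contradiction, and \eqref{heavy} is proved.

Let $u_{B_0}$ be equal to $0$ on the light discs and to $h$ elsewhere. Then $0\le u_{B_0}\le1_{B_0}$ and $\int u_{B_0}d\sigma\ge cr_0$. By \eqref{heavy},
\[
\sum_{B\in\mathcal B,\ r_B\le r_0}\int_Bu_{B_0}\,d\sigma\le\sum_{B\ \rm heavy}\mu(B)\le CM^{10}r_0 .
\]
Hence $u=\sum_{B\in\mathcal B}u_B$ satisfies $\int u\,d\sigma\ge c\sum r_B$ and $\int u^2d\sigma\le CM^{10}\sum r_B$. The Cauchy--Schwarz inequality now gives $\sum r_B\le CM^{10}\sigma(K)$.
\end{proof}

\begin{proof}[Proof of theorem \ref{planar}]
By the coarea formula,
\[
\int_U\delta^{s-1}dA=\int_0^\infty t^{s-1}\Ha^1(K_t)\,dt,
\]
and we may assume that this is finite. Fix $t$ with $\Ha^1(K_t)<\infty$. Let $\zeta\in\mathrm{Bad}(c,\eta)$ have $d=\delta(\zeta)\ge2t/\eta$. Apply lemma \ref{dense} to $K_t$ and $f1_{\{\delta>t\}}$, where $f$ comes from the definition of density. The disc $\ov\Delta(\zeta,Rd)$ lies in a lattice disc $B$ with $4Rd\le r_B<8Rd$. If $a=a(c,\eta)$ is small, then $\capa(K_t\cap B)\ge ar_B$, and \eqref{good} for $K_t$ would imply \eqref{flat1} and \eqref{flat2}. So $B$ is bad for $K_t$. The integral of $\delta^{-1}$ over the points $\zeta$ leading to a given $B$ is at most $Cr_B$. With $L=\lceil1/s\rceil$, proposition \ref{pack} therefore gives
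\[
\int_{\mathrm{Bad}(c,\eta)\cap\{t\le\eta\delta/2\le2^Lt\}}\delta^{-1}dA\le Cs^{-10/11}\Ha^1(K_t).
\]
Multiply by $t^{s-1}$ and integrate in $t$. The theorem follows because $\int_{2^{-L}T}^Tt^{s-1}dt\ge T^s/(2s)$.
\end{proof}

\section{Behaviour of the slices under scaling}

\noindent Let $W$ be as in proposition \ref{split}, of dimension $m\ge1$, and let $\Gamma=\Aut(W)$. Write $B(w,R)$ for the balls of $g$, put $B_R=B(o,R)$ for a fixed $o\in W$, and fix $R_0$ with $\Gamma B_{R_0}=W$. Since $D\times W$ is biholomorphic to a domain in $\C^n$, there is a nowhere vanishing holomorphic $m$-form $\omega$ on $W$.

A \emph{weighted chart} consists of the following data:
\begin{itemize}
\item a bounded pseudoconvex open set $G\subset\C^m$, a unit vector $v$, and a holomorphic map $p:G\to W$;
\item an open set $W'\subset W$ and a holomorphic map $F:W'\to G$ with $p\circ F=\mathrm{id}$;
\item a nowhere vanishing holomorphic function $f$ on $W'$, and a number $s\in(0,1/2]$.
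\end{itemize}
We abbreviate $\delta\circ F$ to $\delta$. The \emph{measure} of the chart is $\nu=|f|\,\delta^{s-1}F^*dV$, extended by zero to $W$. Replacing $p,F,f$ by $\gamma^{-1}\circ p$, $F\circ\gamma$, $f\circ\gamma$ with $\gamma\in\Gamma$ gives another weighted chart, which we call a translate of the first.

\begin{thm}\label{scaling}
There is no sequence of weighted charts with $0<\nu_j(W)<\infty$ such that, for all $R,c,\eta$,
\begin{equation}\label{hyp}
\nu_j\Big(\{w:B(w,R)\not\subset W_j'\}\cup F_j^{-1}\big(\mathrm{Bad}(c,\eta)\big)\Big)=o\big(\nu_j(W)\big).
\end{equation}
\end{thm}

\noindent We start with estimates for one chart. Let $X=F^*v$, which is also $dp(v)$. For each $w\in W'$ there is a $\gamma\in\Gamma$ with $\gamma w\in B_{R_0}$, and then $|X(w)|_g\le C|d(\gamma\circ p)(v)|$, the last norm being that of $\C^n$. The maps $\gamma\circ p$ are uniformly bounded. Hence
\begin{equation}\label{X}
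\delta|X|_g\le C,\qquad\text{and $F(w)$ is $(c/C)$-dense whenever $\delta|X|_g\ge c$ at $w$.}
\end{equation}
Write $F^*(dx_1\wedge\dots\wedge dx_m)=J\omega$, and put
\[
b=(fJ^2)^{1/(1-s)},\qquad Y=bX,\qquad \kappa=Y(\log b).
\]
These are multivalued, but their branches differ by constant factors of modulus one. Up to a fixed normalization, $\nu=(|b|/\delta)^{1-s}|\omega|^2$.

\begin{lem}\label{koebe}
If $B_{R+1}\subset W'$ then, with constants independent of the chart,
\[
\sup_{B_R}\Big(\frac{|b|}\delta\Big)^{1-s}\le C_R\,\nu(B_{R+1}),\qquad |Y|_g\le C\frac{|b|}\delta,\qquad
\sup_{B_R}\Big(\frac{|b|}\delta+|\kappa|\Big)\le C_R\sup_{B_{R+1}}|Y|_g .
\]
\end{lem}

\begin{proof}
The first estimate is the sub-mean value inequality, since $\log(|b|/\delta)$ is plurisubharmonic. The second follows from \eqref{X}. For the third, let $A=\sup_{B_{R+1}}|Y|_g$ and $w\in B_R$, and work in a coordinate ball of fixed size about $w$. By Cauchy's estimates and Gronwall's inequality, the complex integral curve $w(t)$ of $Y$ through $w$ exists for $|t|<c_R/A$ and satisfies $|w'(t)-w'(0)|\le|w'(0)|/2$ there. So it is injective. Thus $F(w(t))=F(w)+x(t)v$, where $x$ is univalent and $x'(t)=b(w(t))$. Koebe's theorem gives $\delta(w)\ge c_R|b(w)|/(4A)$, and Bieberbach's inequality gives $|\kappa(w)|=|x''(0)/x'(0)|\le4A/c_R$.
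\end{proof}

\noindent Neither \eqref{X} nor lemma \ref{koebe} uses the fact that $\aut(W)=0$. Both hold equally with $\Om$ and a cocompact discrete subgroup of $\Aut(\Om)$ in place of $W$ and $\Gamma$.

\begin{proof}[Proof of theorem \ref{scaling}]
Suppose that such a sequence exists. We pass to subsequences without comment.

\step{Step I:} \emph{Choice of the base points.} Let $E_j$ be the union of the sets in \eqref{hyp} over $R,1/c,1/\eta\in\{1,\dots,n_j\}$. If $n_j\to\infty$ slowly, then $\nu_j(E_j)\le e_j\nu_j(W)$ with $0<e_j\to0$. Put $\nu_j'=\nu_j+e_j^{-1}\nu_j|_{E_j}$, and let $M_R$ be the multiplicity of the family $\{\gamma B_R\}_{\gamma\in\Gamma}$. Then
\[
\sum_{\gamma}\sum_{R=1}^\infty2^{-R}M_R^{-1}\nu_j'(\gamma B_R)\le2\nu_j(W)\le2\sum_\gamma\nu_j(\gamma B_{R_0}).
\]
So some $\gamma$ has $\nu_j(\gamma B_{R_0})>0$ and $\nu_j'(\gamma B_R)\le2^{R+2}M_R\,\nu_j(\gamma B_{R_0})$ for all $R$. Translate the chart by this $\gamma$ and multiply $f_j$ by a constant. We obtain, for every $R$,
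\begin{equation}\label{norm}
\nu_j(B_{R_0})=1,\qquad\nu_j(B_R)\le C_R,\qquad\nu_j(B_R\cap E_j)\to0 .
\end{equation}
In particular $B_{R_0}\not\subset E_j$ for large $j$, so every compact subset of $W$ eventually lies in $W_j'$.

\step{Step II:} \emph{The limit equation.} Choose branches of $b_j$ on connected open sets that exhaust $\tW$. By \eqref{norm} and lemma \ref{koebe}, $Y_j\to Y$ and $\kappa_j\to\kappa$ locally uniformly on $\tW$, the functions $|b_j|/\delta_j$ are locally uniformly bounded, and $Y\not\equiv0$. Each deck transformation multiplies $Y$ and $\kappa$ by a common constant of modulus one. Let $Z$ be the zero set of $Y$. For $w\in\tW\setminus Z$ consider the system
\begin{equation}\label{ode}
z'=y\,Y(z),\qquad y'=-y^2\kappa(z),\qquad z(0)=w,\quad y(0)=1,
\end{equation}
in a complex variable $\zeta$, and let $\phi_w$ be the germ at $0$ of the projection of $z(\zeta)$ to $W$. It is not constant. Along a solution of the same system with $Y_j,\kappa_j$ in place of $Y,\kappa$, the product $y\,b_j(z)$ is constant, and hence
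\begin{equation}\label{line}
F_j(z(\zeta))=F_j(w)+\zeta\,b_j(w)v_j .
\end{equation}

Call an open half-plane $H\ni0$ \emph{natural} for $w$ if $\phi_w$ extends to a holomorphic map $H\to W$, but does not extend, as a map to $W$, across any point of $\pa H$. There is at most one such half-plane, since of two distinct half-planes containing $0$, one meets the boundary of the other. We use the following observation twice.

\medskip

$(*)$ \emph{Suppose that $\phi_w$ extends to a half-plane $H\ni0$ and across a point of $\pa H$. Then there is a connected open set $T$, containing $0$ and meeting $\pa H$, on which \eqref{ode} has a solution for all data sufficiently close to $(w,Y,\kappa)$.}

\medskip

\noindent Indeed, lift the extension to $\tW$. The lift meets $Z$ on a discrete set of parameters, and elsewhere it gives a solution of \eqref{ode} by analytic continuation. Join $0$ to $\pa H$ by an arc avoiding this set, and let $T$ be a thin neighbourhood of the arc.

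\step{Step III:} \emph{Almost every $w\in\tW\setminus Z$ has a natural half-plane.} On compact subsets of $\tW\setminus Z$, both $|b_j|/\delta_j$ and $\delta_j|X_j|_g=|Y_j|_g\,\delta_j/|b_j|$ lie between positive constants for large $j$. By \eqref{norm} we may thus assume that almost every $w\in\tW\setminus Z$ projects into only finitely many $E_j$. Fix such a $w$. By \eqref{X}, the points $F_j(w)$ are $c$-dense for a fixed $c$, so they are $(1/n_j)$-flat for large $j$.

Parametrize the slice through $F_j(w)$ by the right side of \eqref{line}. We get planar open sets $U_j\ni0$ with $\dist(0,\pa U_j)$ between positive constants. Let $\ell_j$ be the line, and $U_j'\subset U_j$ the set $\{\delta>t\}$, provided by flatness. By \eqref{flat1} the lines stay away from $0$. Either they converge to a line, which bounds a half-plane $H\ni0$, or they leave every compact set, in which case we put $H=\C$.

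Let $u_j$ be uniformly bounded holomorphic functions on $U_j'$, extended by zero. Covering $\pa U_j'$ by small discs and applying Stokes' theorem bounds the mass of $\ov\pa u_j$ in an open set by a constant times the length of $\pa U_j'$ there. By \eqref{flat2}, this mass tends to zero on compact subsets of $H$. Subtracting Cauchy transforms, we see that a subsequence of $u_j$ converges almost everywhere in $H$ to a holomorphic function. Apply this to the constant $1$, and to the components of $\gamma\circ p_j$ for all $\gamma\in\Gamma$. The first limit is $1$, so the limits of the maps $\gamma\circ p_j$ take values in $\ov W$. Near $0$ they equal $\gamma\circ\phi_w$, by \eqref{line}. Lemma \ref{extend} shows that $\phi_w$ extends to a map $H\to W$, and $H\ne\C$ by Liouville's theorem.

If $\phi_w$ extended across a point of $\pa H$, then $(*)$ and \eqref{line} would give $T\subset U_j$ for large $j$. This contradicts \eqref{flat1}. So $H$ is natural.

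\step{Step IV:} \emph{Every $w\in\tW\setminus Z$ has a natural half-plane $H_w$, and it depends continuously on $w$.} Let $w_i\to w$ have natural half-planes $H_i$. These contain a fixed disc about $0$, so we may assume that they converge to a half-plane or to $\C$. Call the limit $H$. By tautness the maps $\phi_{w_i}$ converge on $H$ to an extension of $\phi_w$, and again $H\ne\C$. If $\phi_w$ extended across a point of $\pa H$, then by $(*)$ the map $\phi_{w_i}$ would extend across a point of $\pa H_i$ for large $i$. So $H$ is natural. Step III and uniqueness now give the assertion.

The same argument shows that $\phi_w(\zeta)$ is continuous on the open set $\{(w,\zeta):\zeta\in H_w\}$. It is holomorphic in $\zeta$, and it is holomorphic in $w$ for small $\zeta$. By Morera's theorem and the identity theorem it is holomorphic in $(w,\zeta)$.

\step{Step V:} \emph{There are a nowhere vanishing holomorphic function $u$ and a positive function $\lambda$ on $\tW\setminus Z$ such that}
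\begin{equation}\label{half}
H_w=\{\zeta:\Re(\zeta/u(w))>-\lambda(w)\}.
\end{equation}
Write $H_w=\{\Re(\zeta e^{-i\theta(w)})>-d(w)\}$, with $\theta$ and $d>0$ locally defined and continuous. Let $w$ vary in a small complex disc, and let $q(w)\in H_w$ be holomorphic. Embed the Stein manifold $W$ properly in some $\C^N$. Since $H_w$ is natural, the Taylor series of $\phi_w$ at $q(w)$, as a map to $\C^N$, has radius of convergence exactly $d+\Re(qe^{-i\theta})$. This function is continuous, so by Hartogs' theorem
\begin{equation}\label{hartogs}
-\log\big(d+\Re(qe^{-i\theta})\big)\quad\text{is subharmonic.}
\end{equation}
Take $q=te^{ih}$, where $h$ is holomorphic and $\Re h$ is the Poisson integral of the boundary values of $\theta$, and let $t\to\infty$. We find that $-\log\cos(\theta-\Re h)$ is subharmonic. It is non-negative with boundary values zero, so $\theta=\Re h$. Thus $\theta$ is pluriharmonic.

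Locally, therefore, $\theta=\arg u$ with $u$ holomorphic and unique up to a positive factor, and \eqref{half} holds with $\lambda=d/|u|$. Now take $q=u\cdot(t-h)$ in \eqref{hartogs}, where $\Re h$ is the Poisson integral of $\lambda$ and $t$ is a large constant. The maximum principle gives $\lambda\ge\Re h$, so $\lambda$ is plurisuperharmonic.

It remains to show that $u$ is single valued. The fundamental group of $\tW\setminus Z$ is generated by conjugates of small loops about smooth points of $Z$ of codimension one. Lift $\lambda$ from a punctured transversal disc at such a point to the upper half-plane. We get a positive continuous superharmonic function with $\lambda(\tau+1)=A\lambda(\tau)$ for some $A>0$. Its restriction to a horizontal line is integrable against the Poisson kernel, so $A=1$. Hence the monodromy of $u$ is trivial.

\step{Step VI:} \emph{A one-parameter group.} Let $S=iuY$ on $\tW\setminus Z$. For a solution of \eqref{ode} and small $\zeta$, the homogeneity of the system gives $\phi_{z(\zeta)}(\xi)=\phi_w(\zeta+\xi/y(\zeta))$. So $H_{z(\zeta)}=y(\zeta)(H_w-\zeta)$. Comparing arguments in \eqref{half}, we get $u(z(\zeta))=u(w)y(\zeta)$. It follows that $t\mapsto z(itu(w))$ is the integral curve of $S$ through $w$.

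By \eqref{half}, the map $w\mapsto\phi_w(itu(w))$ is defined and holomorphic on all of $\tW\setminus Z$ for each real $t$. By Riemann's extension theorem and lemma \ref{extend} it extends to a holomorphic map $\tW\to W$. For small $t$, lift this to the map $\Psi_t:\tW\to\tW$ that agrees with the local flow of $S$ near a fixed point outside $Z$. By the identity theorem, $\Psi_0=\mathrm{id}$ and $\Psi_t\circ\Psi_{t'}=\Psi_{t+t'}$ for small $t,t'$. So the $\Psi_t$ are automorphisms. Being isometries that depend continuously on $t$ on an open set, they do so everywhere. Hence $S$ extends to a non-zero element of $\aut(\tW)$.

If a deck transformation multiplies $Y$ and $\kappa$ by $e^{i\alpha}$, then it multiplies the half-planes $H_w$ by $e^{-i\alpha}$, and so it multiplies $S$ by a positive constant. This contradicts lemma \ref{twist}.
\end{proof}

\noindent The use of pseudoconvexity for the domain of a complex flow, as in Step V, has a precedent in the work of Forstneri\v c \cite{Forstneric}.

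\section{The size of the boundary}

\begin{proof}[Proof of theorem \ref{B}]
By proposition \ref{split}, an irreducible non-symmetric $\Om$ has discrete automorphism group. So in all cases we may take $W=\Om$. Fix a unit vector $v$. We claim that for some $\ep>0$,
\begin{equation}\label{strong}
\int_{\Om'}\delta^{\ep-1}dV=\infty\quad\text{for every bounded realization $\Om'$ of $\Om$.}
\end{equation}
If not, there are numbers $s_j\to0$ and biholomorphisms $F_j$ from $\Om$ onto bounded domains $G_j$ with $\int_{G_j}\delta^{s_j-1}dV<\infty$. Take $p_j=F_j^{-1}$, $W_j'=W$ and $f_j=1$. Theorem \ref{planar} and Fubini's theorem bound the left side of \eqref{hyp} by $Cs_j^{1/11}\nu_j(W)$. This contradicts theorem \ref{scaling}.

Since $\dist(x,\pa\Om')\le\delta(x)$, the first assertion follows from \eqref{strong}. If the upper box dimension of $\pa\Om'$ were less than $2n-1+\ep$, then $N_r(\pa\Om')$ would have volume $O(r^{1-\ep'})$ for some $\ep'<\ep$, and the integral would converge.
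\end{proof}

\noindent For general sets, finite Hausdorff measure gives no bound on the volume of neighbourhoods. Here the group action supplies a substitute.

\begin{prop}\label{apriori}
Let $\Om$ be as in theorem \ref{A} and let $v$ be a unit vector. Then $\int_\Om\delta^{s-1}dV\le C/s$ for $0<s\le1/2$.
\end{prop}

\begin{proof}
We use the notation of section 5 for $\Om$ and a cocompact discrete group $\Gamma$, with $F=p=\mathrm{id}$ and $f=1$. All constants are independent of $s$.

Let $U$ be a slice with $\Ha^1(\pa U)<\infty$. By lemma \ref{dense} and Painlev\'e's inequality, its $c$-dense points with $r\le\delta<2r$ have area at most $Cr\Ha^1(\pa U)$. Sum over dyadic $r$ and integrate over the slices, using Eilenberg's inequality. The set $\mathcal D_c$ of $c$-dense points of $\Om$ thus satisfies
\begin{equation}\label{D}
\nu(\mathcal D_c)\le C(c)\,\Ha^{2n-1}(\pa\Om)/s .
\end{equation}

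The maps $\gamma\in\Gamma$ are uniformly bounded, so the quantitative inverse function theorem gives $\dist(\gamma x,\pa\Om)\ge c|\det\gamma'(x)|^2$ for $x\in B_{R_0}$. Hence $\nu(\gamma B_{R_0})$ is bounded independently of $\gamma$. Fix $A$ larger than the exponential growth rate of the orbit $\Gamma o$, and put $q_\gamma=\exp(-A(d_g(o,\gamma o)-T)^+)$ for $T>0$. Then $\Sigma=\sum q_\gamma\nu(\gamma B_{R_0})$ is finite. Covering $B_{R_0+3}$ by finitely many translates of $B_{R_0}$ gives $\sum q_\gamma\nu(\gamma B_{R_0+3})\le C_1\Sigma$, with $C_1$ independent of $T$. So at least half of $\Sigma$ comes from those $\gamma$ with
\[
\nu(\gamma B_{R_0+3})\le2C_1\nu(\gamma B_{R_0}).
\]

Translate the chart by such a $\gamma$ and normalize it so that $B_{R_0}$ has measure one. By lemma \ref{koebe}, $|b|/\delta$ and $|Y|_g$ are at most $C$ on $B_{R_0+2}$, while $\sup_{B_{R_0+1}}|Y|_g\ge c$. So $|Y|_g\ge c/2$ on a ball of fixed size in $B_{R_0+2}$. On this ball both $|b|/\delta$ and $\delta|X|_g$ are bounded below. By \eqref{X}, in the original chart,
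\[
\nu(\mathcal D_{c'}\cap\gamma B_{R_0+2})\ge c'\nu(\gamma B_{R_0})
\]
for a fixed $c'>0$. Summing and using \eqref{D} gives $\Sigma\le C/s$. Now let $T\to\infty$.
\end{proof}

\begin{proof}[Proof of theorem \ref{A}]
Let $\Phi:D\times W\to\Om$ be the biholomorphism of proposition \ref{split}, with $D\subset\C^k$, and suppose that $m=\dim W\ge1$. If $k=0$, proposition \ref{apriori} contradicts \eqref{strong}. Assume that $k\ge1$.

\step{Step I:} \emph{A chart for $W$.} Fix $z_0\in D$ and a linear map $\pi:\C^n\to\C^k$ for which $\Lambda(w)=\det\pa_z(\pi\circ\Phi)(z_0,w)$ is not identically zero. Let $v\in\ker\pi$ be a unit vector. For $t>0$ the map $\Theta(w)=(t\,\pi\Phi(z_0,w),\Lambda(w))$ is bounded and holomorphic on $W$. Let $\Theta_0=(t\xi_0,\Lambda_0)$ be a point of largest norm in the closure of its range. We take $t$ so small that $\Lambda_0\ne0$. For $A>0$ the function
\[
h=\exp\big(A\langle\Theta-\Theta_0,\Theta_0\rangle\big)
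\]
satisfies $\sup|h|=1$ and $|h|\le\exp(-A|\Theta-\Theta_0|^2/2)$. Put $W'=\{|h|>1/2\}$.

If $A$ is large, then on $W'$ we have $|\Lambda|\ge|\Lambda_0|/2$, and $\pi\Phi(z_0,w)$ is as close to $\xi_0$ as we wish. The maps $\pi\Phi(\cdot,w)$ are uniformly bounded. So there are a ball about $z_0$ and a neighbourhood $O$ of $\xi_0$ such that, for $\xi\in O$ and $w\in W'$, the equation $\pi\Phi(z,w)=\xi$ has a unique solution $z_\xi(w)$ in that ball, and it is holomorphic in $w$. By proposition \ref{apriori} and Fatou's lemma we can choose $\xi\in O$ so that $G=\Om\cap\pi^{-1}(\xi)$ satisfies
\begin{equation}\label{upper}
\int_G\delta^{s-1}dV\le C/s
\end{equation}
for a sequence of values $s\to0$. From now on $s$ runs through this sequence.

Regard $G$ as an open subset of $\C^m$. Let $p:G\to W$ be the second component of $\Phi^{-1}$, and put
\[
F(w)=\Phi(z_\xi(w),w),\qquad f=h^N,\qquad N=\lceil10\log(1/s)\rceil .
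\]
This is a weighted chart; call its measure $\nu_s$. Note that $F(W')$ is open and closed in $p^{-1}(W')$.

\step{Step II:} \emph{For every $\ep>0$ we have $\nu_s(W)\ge c_\ep s^{\ep-1}$ when $s$ is small.} We may assume that $\ep<1$. Put $\lambda=e^{-\ep/10}$, and write $h$ also for $h\circ p$. Choose a ball $Q$ and a number $\delta_0>0$ such that $2Q\subset F(W')$, and $|h|>\lambda$ and $\delta>\delta_0$ on $2Q$. Let $0\le\chi\le1$ now be a smooth function which is $0$ on $[0,3/5]$ and $1$ on $[3/4,1]$. Define
\[
u=\chi(|h|)\,h^N\min\{1,(\delta/\delta_0)^s\}\ \text{ on }F(W'),\qquad u=0\ \text{ elsewhere}.
\]
On each slice of $G$ this function is locally Lipschitz and tends to zero at the boundary. It is holomorphic on $2Q$. Along the slices $|h'|\le1/\delta$, and $(3/4)^N\le s^2$, so that
\[
|\ov\pa u|\le Cs\,|h|^N\delta^{s-1}1_{F(W')}+Cs^2\delta^{s-1}.
\]
The Cauchy--Pompeiu formula gives $\lambda^N\le C\int|\ov\pa u|\,dA$ on every slice that meets $Q$. Integrating over these slices and using \eqref{upper}, we get
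\[
\lambda s^\ep\le\lambda^N\le Cs\,\nu_s(W)+Cs,
\]
with $C$ independent of $s$. This proves the claim.

\step{Step III:} \emph{Conclusion.} Since $|f|\le1$, theorem \ref{planar} and \eqref{upper} give
\[
\nu_s\big(F^{-1}(\mathrm{Bad}(c,\eta))\big)\le Cs^{1/11-1}.
\]
By cocompactness the Kobayashi distance of $W$ is at most a constant times $d_g$. So for each $R$ the Schwarz--Pick lemma provides $\lambda_R\in(0,1)$ such that $B(w,R)\subset W'$ whenever $|h(w)|>\lambda_R$. By \eqref{upper},
\[
\nu_s\{|h|\le\lambda_R\}\le C\lambda_R^N/s\le Cs^{\ep_R-1},\qquad \ep_R=10\log(1/\lambda_R)>0 .
\]
By Step II both bounds are $o(\nu_s(W))$. This contradicts theorem \ref{scaling}. Hence $W$ is a point and $\Om$ is biholomorphic to $D$.
\end{proof}

\section{Applications}

\noindent The characterization of the polydisc in \cite[Theorem 8.2]{MV} needs a corner at which the defining functions have independent differentials. In the presence of a compact quotient, theorem \ref{A} gives symmetry however the faces meet.

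\begin{cor}
Let $\Om\subset\C^n$ be a bounded domain with a compact quotient. Suppose that $\Om$ is an analytic polyhedron, generic or not, or that $\pa\Om$ is covered by finitely many Lipschitz images of $[0,1]^{2n-1}$. Then $\Om$ is biholomorphic to a bounded symmetric domain, and in particular it is contractible.
\end{cor}

\begin{proof}
The boundary of an analytic polyhedron is a compact subset of a proper real analytic set. So $\Ha^{2n-1}(\pa\Om)<\infty$ in both cases.
\end{proof}

\noindent In the other direction, the irregularity of the domains produced by simultaneous uniformization cannot be removed by changing the embedding.

\begin{cor}
Let $\Om$ be the universal cover of a non-isotrivial Kodaira fibration. There is an $\ep>0$ such that the boundary of every bounded domain in $\C^2$ biholomorphic to $\Om$ has infinite $3$-dimensional Hausdorff measure and upper box dimension at least $3+\ep$.
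\end{cor}

\begin{proof}
The manifold $\Om$ is biholomorphic to a bounded domain \cite{Griffiths}. It is not the bidisc, because the fibration has positive signature. So $\Aut(\Om)$ is discrete by a theorem of Shabat (see \cite[Theorem 3]{KLW}). Theorems \ref{A} and \ref{B} now apply.
\end{proof}

\noindent Besides the questions on Hausdorff dimension and on finite volume mentioned in the introduction, we leave open whether theorem \ref{B} holds for a product $D\times W$ in which both factors have positive dimension.

\end{document}
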